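\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{euscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\I{\mathbb{I}}
\def\CP{\mathbb{CP}}
\def\cO{\mathcal{O}}
\def\cU{\mathcal{U}}
\def\cG{\mathcal{G}}
\def\cF{\mathcal{F}}
\def\cR{\mathcal{R}}
\def\cM{\mathcal{M}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Infinite loop spaces and smooth hypersurfaces]
{Infinite loop spaces and smooth hypersurfaces of fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

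\begin{abstract}
We determine the stable topology of the space of smooth complex projective
hypersurfaces of a fixed degree $d\ge 3$ as the dimension grows. Their
equations form a commutative $\I$-monoid, and the plus construction on its
limit is an infinite loop space with the homotopy type of
$Q(\Sigma\CP^\infty_+)[\frac1{d-1}]$. The homology stabilizes once $d-1$
is inverted, and over the integers it is eventually periodic.

In the course of the proof we show that the gradient map from smooth forms
in $n$ variables to continuous maps is an isomorphism on homology with
field coefficients below degree $\lfloor\frac{d-1}2\rfloor(n-1)$. The
previously known range was independent of $n$. It follows that the moduli
space of smooth cubic $N$-folds has no rational cohomology in degrees $1$
to $N$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an integer $d\ge 3$, and let $\cU(n)$ be the space of complex forms of
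degree $d$ in $n$ variables that define a smooth hypersurface in
$\CP^{n-1}$. The quotient $\cM(n)=\cU(n)/GL_n(\C)$ is the moduli space of
such hypersurfaces. A form is smooth exactly when its gradient vanishes
only at the origin. So we have a map
\[
\nabla:\cU(n)\longrightarrow\cG(n),
\]
where $\cG(n)$ is the space of continuous maps $g:\C^n\to\C^n$ with
$g^{-1}(0)=\{0\}$ and $g(\lambda z)=\lambda^{d-1}g(z)$ for all
$\lambda\in\C$.

These spaces are well understood when the degree is large. Following the
motivic results of Vakil and Wood \cite{VW}, and using the method of
Vassiliev \cite{Vas}, Tommasi \cite{Tom} proved that
$H^i(\cM(n);\Q)=0$ for $0<i<\frac{d+1}2$. Aumonier \cite{Aum} showed that
$\nabla$ is an isomorphism on integral homology below degree
$\frac{d-1}2$. Neither bound improves with $n$, and for cubics they say
nothing beyond the first cohomology group. It is natural to ask what happens
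when the degree is fixed and the dimension grows. Banerjee \cite{Ban}
proved that the normalized class of $\cU(n)$ converges in the completed
Grothendieck ring of varieties. To our knowledge it has remained open
whether the homology stabilizes, and what the limit is. Here we answer both
questions.

Adding the $d$-th power of a new variable defines a map
$\cU(n)\to\cU(n+1)$. Write $\cU_\infty$ for the homotopy colimit,
$\cU_\infty^+$ for its plus construction, and
$Q=\Omega^\infty\Sigma^\infty$.

\begin{theorem}\label{main}
For every $d\ge 3$ the space $\cU_\infty^+$ is an infinite loop space
under the addition of forms in disjoint sets of variables. There is a weak
equivalence of spaces
\[
\cU_\infty^+\simeq Q(\Sigma\CP^\infty_+)\big[\tfrac1{d-1}\big].
\]
\end{theorem}

The limit is approached at a rate governed by the following result, in
which both $n$ and $d$ are arbitrary.

\begin{theorem}\label{range}
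Let $d\ge3$ and $\rho=\lfloor\frac{d-1}2\rfloor(n-1)$. The map
$\nabla:\cU(n)\to\cG(n)$ is an isomorphism on $H_i$ for $i<\rho$ with
coefficients in any field, and for $i<\rho-1$ with coefficients in $\Z$.
\end{theorem}

Roughly speaking, this multiplies the known range by the dimension of the
projective space. We do not claim that $\rho$ is optimal. From the two
theorems we obtain

\begin{corollary}\label{stability}
Let $d\ge3$.
\begin{enumerate}
\item The maps $\cU(n)\to\cU(n+1)$ are isomorphisms on
$H_i(-;\Z[\frac1{d-1}])$ for $i<n-2$.
\item For each $i$, the isomorphism type of $H_i(\cU(n);\Z)$ is an
eventually periodic function of $n$.
\item $H^i(\cM(n);\Q)=0$ for $0<i<\lfloor\frac{d-1}2\rfloor(n-1)$.
\end{enumerate}
\end{corollary}

\noindent Integral stability fails: for cubics the group $H_2(\cU(n);\Z)$
eventually alternates between $\Z/2$ and $0$. Our methods apply equally to
the spaces of holomorphic self-maps of $\CP^{n-1}$ of a fixed degree, see
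Theorem \ref{endo}.

The infinite loop space in Theorem \ref{main} is produced by the method
that Adem, G\'omez, Lind and Tillmann \cite{AGLT} devised for spaces of
commuting matrices. They organize a sequence of spaces with a block sum
into a commutative $\I$-monoid. When the permutations act through a
connected group, they recognize the plus construction on the limit as an
infinite loop space. For us the block sum is the Thom--Sebastiani sum
$f(x)+g(y)$ and the connected group is $GL_n(\C)$. This structure supplies
the stabilization maps, and it turns the homological statement of Theorem
\ref{range} into the determination of a homotopy type.

For Theorem \ref{range} we use Vassiliev's simplicial resolution, together
with approximation by real polynomials as in \cite{Mos} and \cite{Aum}.
In those arguments the resolution is cut off as soon as \emph{some} set of
points fails to impose independent conditions. We go on well past this
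point, and show that the sets which fail have large codimension. Sets of
Cayley--Bacharach type play a similar role in \cite{Ban}. Our estimate
rests on a linear version of Kneser's addition theorem \cite{MZ}.

The paper is arranged in the following way. Section \ref{monoids} recalls
the criterion of \cite{AGLT} and introduces our $\I$-monoids. In Section
\ref{special} we estimate the dimension of the set of forms whose singular
points are in special position, and in Section \ref{comparing} we use the
estimate to prove Theorem \ref{range}. Section \ref{identifying}
identifies the infinite loop space. The last section contains the
applications to stability and to moduli spaces.

\section{Commutative $\I$-monoids of forms}\label{monoids}

Throughout the paper we put $k=d-1\ge2$ and $P=\CP^{n-1}$.

\subsection{Limit spaces and infinite loop spaces}
Let $\I$ be the category whose objects are the sets $\{1,\dots,n\}$,
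$n\ge0$, and whose morphisms are the injections. A commutative $\I$-monoid
is a functor $X$ from $\I$ to spaces with a natural, associative and unital
product $\mu:X(m)\times X(n)\to X(m+n)$ that is commutative up to the
action of the block shuffle. The unit gives each $X(n)$ a base point, fixed
by $\Sigma_n$. The standard inclusion induces the map
$x\mapsto\mu(x,*)$, and $X_\infty$ denotes the telescope of these maps.

A connected space is \emph{abelian} if its fundamental group acts trivially
on all its homotopy groups. We need the connected case of
\cite[Theorem 3.1]{AGLT}.

\begin{theorem}[Adem--G\'omez--Lind--Tillmann]\label{aglt}
Let $X$ be a commutative $\I$-monoid with every $X(n)$ path connected.
Suppose that $\Sigma_\infty$ acts trivially on $H_*(X_\infty)$, that the
commutator subgroup of $\pi_1(X_\infty)$ is perfect, and that $X_\infty^+$
is abelian. Then $X_\infty^+$ is equivalent to the homotopy fiber of
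\[
\Omega B\Big(\bigsqcup_n E\Sigma_n\times_{\Sigma_n}X(n)\Big)
\longrightarrow\Omega B\Big(\bigsqcup_nB\Sigma_n\Big),
\]
and so is an infinite loop space.
\end{theorem}

The equivalence is induced by the group completion map and is natural in
$X$. The hypotheses will be checked with the help of the next proposition.
The argument is a familiar one in algebraic K-theory \cite{Wag}, and a
stronger statement, due to Gritschacher, is recorded in
\cite[Remark 3.2]{AGLT}.

\begin{proposition}\label{nilpotent}
Let $X$ be a commutative $\I$-monoid with every $X(n)$ path connected.
Suppose that each permutation acts on $X(n)$ by a map freely homotopic to
the identity. Then the commutator subgroup of $\pi_1(X_\infty)$ is perfect
and $X_\infty^+$ is nilpotent. If every $\pi_1(X(n))$ is abelian, then
$X_\infty$ is abelian.
\end{proposition}

\begin{proof}
Write $\oplus$ for the product that $\mu$ induces on homotopy groups.
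Permutations act on fundamental groups by inner automorphisms. Hence
$a\oplus1$ and $1\oplus a$ are conjugate for every $a\in\pi_1(X(n))$. It
follows that $a\oplus a^{-1}\oplus1$ and $b\oplus1\oplus b^{-1}$ are
commutators in $\pi_1(X(3n))$. Their commutator is $[a,b]\oplus1\oplus1$,
which proves the first claim.

The universal cover of $X_\infty^+$ has the homology of the universal
abelian cover $\widetilde X$ of $X_\infty$. Take a homology class of
$\widetilde X$ and a deck transformation. For some $n$ the class comes from
the induced cover of $X(n)$ and the deck transformation comes from a loop
$a$ in $X(n)$. The self-homotopy $(x,t)\mapsto\mu(x,a(t))$ of
$X(n)\to X(2n)$ lifts to the covers, and shows that $1\oplus a$ fixes the
class. As $1\oplus a$ and $a\oplus1$ are conjugate, they define the same
deck transformation. So the abelian group $\pi_1(X_\infty^+)$ acts
trivially on the homology of the universal cover, and $X_\infty^+$ is
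nilpotent by \cite[II.2.18]{HMR}.

Finally, $1\oplus a$ acts trivially on $c\oplus1$ for every
$c\in\pi_i(X(n))$, since this is so in $X(n)\times X(n)$. When the
fundamental groups are abelian we have $1\oplus a=a\oplus1$, and the last
claim follows.
\end{proof}

\subsection{The main examples}\label{examples}
Let $\cU(0)$ be a point. An injection
$\alpha:\{1,\dots,m\}\to\{1,\dots,n\}$ acts on forms by
\[
(\alpha_*f)(x_1,\dots,x_n)=f(x_{\alpha(1)},\dots,x_{\alpha(m)})
+\frac1d\sum_{j\notin\operatorname{im}\alpha}x_j^d,
\]
and we set $\mu(f,g)=f(x)+g(y)$, with $x$ and $y$ disjoint sets of
variables. Both operations preserve smoothness, because
$\nabla\mu(f,g)=\nabla f\times\nabla g$. They make $\cU$ a commutative
$\I$-monoid.

In the same way $\cG$ is a commutative $\I$-monoid. The product is
$g\times g'$, and an injection acts by $z_j\mapsto z_j^k$ in each new
coordinate. The gradient is a map of commutative $\I$-monoids. Let $\cF$ be
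the commutative $\I$-monoid defined like $\cG$, but with $k$ replaced by
$1$. Then $\cF(n)$ deformation retracts to the space of $S^1$-equivariant
self-maps of $S^{2n-1}$, and
\[
\theta:\cF\longrightarrow\cG,\qquad
\theta(g_1,\dots,g_n)=(g_1^k,\dots,g_n^k),
\]
is a map of commutative $\I$-monoids. The polynomial maps in $\cG(n)$ form
a further commutative $\I$-monoid $\cR$.

The spaces $\cU(n)$ and $\cR(n)$ are complements of proper subvarieties in
complex vector spaces, so they are connected. The space $\cG(n)$ consists
of the nowhere zero sections of the bundle
\[
E=\cO(k)^{\oplus n}\longrightarrow P.
\]
It is connected because $S^{2n-1}$ is $(2n-2)$-connected, and the same
applies to $\cF(n)$. In each case the permutation action extends to an
action of the connected group $GL_n(\C)$. It is given by $f(z)\mapsto
f(Az)$ on forms and by $g(z)\mapsto A^{T}g(Az)$ on maps. This establishes

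\begin{proposition}\label{examples satisfy}
The commutative $\I$-monoids $\cU$, $\cR$, $\cF$ and $\cG$ satisfy the
hypotheses in the first two sentences of Proposition \ref{nilpotent}.
\end{proposition}

\section{Singular points in special position}\label{special}

Fix $m\ge1$ and $n\ge2$. A finite set $T\subset P$ is
\emph{$m$-independent} if for each $y\in T$ some form of degree $m$
vanishes on $T-\{y\}$ but not at $y$. This is linear independence in the
$m$-th Veronese embedding. A minimal dependent set is a \emph{circuit}. If
$T$ is independent and $T\cup\{x\}$ is not, then $T\cup\{x\}$ contains a
unique circuit. This circuit contains $x$, and deleting any one of its
points from $T\cup\{x\}$ leaves an independent set.

\subsection{The size of a circuit}
For subspaces $A,A'$ of an algebra, $AA'$ denotes the span of all products.
The following is a case of Kneser's theorem for codes \cite{MZ}. We include
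the short standard proof.

\begin{lemma}\label{kneser}
Let $C$ be a finite set, and let $A,A'\subset\C^C$ be subspaces containing
$1$. Suppose that the only functions $h$ with $hAA'\subset AA'$ are the
constants. Then $\dim AA'\ge\dim A+\dim A'-1$.
\end{lemma}

\begin{proof}
If a subspace of $\C^C$ contains a unit, then its units are Zariski dense
in it. We claim that for any two subspaces $A,A'$ containing $1$ there are
a unital subalgebra $H$ and an $H$-module $M$ with
\[
A'\subset M\subset AA',\qquad \dim H+\dim M\ge\dim A+\dim A'.
\]
If $Ab\subset A'$ for all units $b\in A'$, take $M=A'$ and let $H$ be
generated by $A$. Otherwise choose a unit $b\in A'$ with
$Ab\not\subset A'$, and replace the pair by $(A\cap b^{-1}A',\,A'+Ab)$. The
sum of the dimensions is unchanged, the new product lies in $AA'$, and the
first space is smaller. The claim follows by induction on $\dim A$.

Apply the claim to $(a^{-1}A,A')$ for each unit $a\in A$. We get $H_a$ and
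$M_a$ with $aA'\subset aM_a\subset AA'$. There are only finitely many
unital subalgebras of $\C^C$, so one of them, $H$, occurs for a Zariski
dense set of units $a$. These units span $A$. Hence $AA'$ is the sum of the
corresponding $aM_a$ and is an $H$-module. By hypothesis $H=\C$, and the
inequality follows.
\end{proof}

\begin{lemma}\label{circuit}
Let $C$ be a circuit with $s$ points, spanning an $r$-dimensional subspace
of $\C^n$. Then $s\ge m(r-1)+2\ge3$, and
\[
s+(n-r)(s-r)\ge m(n-1)+2.
\]
\end{lemma}

\begin{proof}
Choose an affine chart containing $C$, and let $A_j\subset\C^C$ consist of
the restrictions of polynomials of degree at most $j$. Then $\dim A_1=r\ge2$
and $A_{j+1}=A_jA_1$. Since $C$ is a circuit, $A_m$ is a hyperplane whose
equation has no zero coefficient. So only the constant functions preserve
$A_m$. A function that preserves $A_j$ for some $j\le m$ also preserves
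$A_m=A_jA_{m-j}$. Lemma \ref{kneser} therefore gives
$\dim A_{j+1}\ge\dim A_j+r-1$ for $j<m$, and so
$s-1=\dim A_m\ge m(r-1)+1$. In particular $s-r\ge(m-1)(r-1)+1\ge m$, and
the displayed inequality follows.
\end{proof}

The $s$-tuples of points of $P$ that span an $r$-dimensional subspace have
codimension $(n-r)(s-r)$ in $P^s$. Thus Lemma \ref{circuit} says that a
circuit either has many points or is very special.

\subsection{Separating linear systems}
For a finite set $T\subset P$ put $E_T=\bigoplus_{y\in T}E_y$.

\begin{definition}
A linear subspace $V\subset H^0(P,E)$ is \emph{$m$-separating} if the
following hold for every $m$-independent set $T$.
\begin{enumerate}
\item[(S1)] The evaluation map $V\to E_T$ is onto.
\item[(S2)] If $T\cup\{x\}$ is $m$-dependent, then $V\to E_{T\cup\{x\}}$
has rank at least $n|T|+n-2$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{separating}
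The space of gradients of forms of degree $d$ is
$\lfloor\frac{d-1}2\rfloor$-separating. The whole of $H^0(P,E)$ is
$(k-1)$-separating.
\end{lemma}

\begin{proof}
Let $m=\lfloor\frac{d-1}2\rfloor$, and represent points by vectors. If $g$
and $h$ are forms of positive degree with $g(y)\ne0$, then
$\nabla(gh)(y)=0$ forces $h(y)=0$ by Euler's formula, and then
$\nabla h(y)=0$. It follows that $\nabla(gh)(y)$ is an injective linear
function of $\nabla h(y)$.

Given $y\in T$, choose $g$ of degree $m$ that vanishes on $T-\{y\}$ but not
at $y$. The forms $g^2h$ with $\deg h=d-2m\ge1$ are singular along
$T-\{y\}$, and their gradients at $y$ are arbitrary. This proves (S1).

For (S2), pick two points $y_1,y_2\ne x$ in the circuit of $T\cup\{x\}$.
There are forms $g_i$ of degree $m$ that vanish on $T-\{y_i\}$ but not at
$x$. Choose $u$ of degree $d-2m-1$ with $u(x)\ne0$. For every linear form
$\ell$ vanishing at $y_1$ and $y_2$, two of the factors of $ug_1g_2\ell$
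vanish at each point of $T$. So these forms are singular along $T$, and
their gradients at $x$ fill a space of dimension $n-2$.

For $V=H^0(P,E)$ and $m=k-1$ it is enough to see that $T\cup\{x\}$ is
$k$-independent. Multiplying by suitable linear forms shows that $T$ is
$k$-independent. The product of $g_1$, chosen as above, with a linear form
that vanishes at $y_1$ but not at $x$ separates $x$ from $T$.
\end{proof}

\subsection{The dimension estimate}
Let $V$ be $m$-separating, and put $\rho=m(n-1)$. Denote the zero set of a
section $f$ by $Z(f)$. Let $\Conf_s$ be the space of $s$-element subsets of
$P$, and let $\Conf_s^\circ$ be the open subset of independent ones. By
(S1),
\[
Y_s=\{(f,S)\in V\times\Conf_s^\circ: S\subset Z(f)\}
\]
is a vector bundle over $\Conf_s^\circ$, of total dimension $\dim V-s$. Let
$B\subset V$ be the set of $f$ such that $Z(f)$ has at least $\rho$ points
or is dependent. This set is constructible, and we write $\bar B$ for its
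closure. Dimensions in the next statement are complex.

\begin{proposition}\label{dimension}
Let $1\le s<\rho$. Then
\begin{enumerate}
\item $\Conf_s-\Conf_s^\circ$ has codimension at least $\rho+2-s$ in
$\Conf_s$;
\item $\bar B$ has codimension at least $\rho$ in $V$;
\item $\{(f,S)\in Y_s:f\in\bar B\}$ has codimension at least $\rho-s$ in
$Y_s$.
\end{enumerate}
\end{proposition}

\begin{proof}
A dependent set of $s$ points contains a circuit with $s'\le s$ points,
spanning a subspace of some dimension $r$. By Lemma \ref{circuit} this is a
condition of codimension at least $(n-r)(s'-r)\ge\rho+2-s$. This proves
(1).

Let $Y_t'$ be the set of triples $(f,T,x)$ with $(f,T)\in Y_t$,
$x\in Z(f)$ and $T\cup\{x\}$ dependent. Consider the part of $Y_t'$ on
which the circuit has $s'\le t+1$ points and spans a subspace of dimension
$r$. By (S2) its dimension is at most
\[
(t+1)(n-1)-(n-r)(s'-r)+\dim V-(tn+n-2).
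\]
This equals $\dim V+2-(t+1)-(n-r)(s'-r)$. Hence
$\dim Y_t'\le\dim V-\rho$ by Lemma \ref{circuit}. We also have
$\dim Y_\rho\le\dim V-\rho$.

Now let $f\in B$, and let $S\subset Z(f)$ be an independent set with fewer
than $\rho$ points, possibly empty. Add points of $Z(f)$ to $S$ one at a
time, keeping the set independent. Either we reach an independent set $T$
with $\rho$ points, or we stop at a smaller maximal one. In the second case
$T\ne Z(f)$ because $f\in B$, so some $(f,T,x)$ lies in $Y'_{|T|}$. As $T$
has only finitely many subsets, the pairs $(f,S)$ with $f\in B$ form a set
of dimension at most $\dim V-\rho$. Taking $S$ empty gives (2). For
$f\in\bar B-B$ the set $Z(f)$ is finite. So the pairs $(f,S)$ with such an
$f$ form a set of dimension at most $\dim\bar B$, and (3) follows.
\end{proof}

\section{Comparing polynomial and continuous maps}\label{comparing}

By Lemma \ref{separating}, Theorem \ref{range} is a special case of the
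following result.

\begin{theorem}\label{compare}
Let $V\subset H^0(P,E)$ be $m$-separating, let $V^\times$ be the set of its
nowhere zero sections, and let $\rho=m(n-1)$. Then $V^\times\to\cG(n)$ is
an isomorphism on $H_i$ for $i<\rho$ with coefficients in any field, and
for $i<\rho-1$ with coefficients in $\Z$.
\end{theorem}

\begin{proof}
Both spaces are connected, so we may assume that $\rho\ge2$. In this proof
$\dim$ denotes real dimension.

\smallskip
\emph{Step 1: reduction to finite dimensions.}
Let $W_j$ be the complex vector space of sections of $E$ whose components
have the form $p(z,\bar z)/|z|^{2j}$, with $p$ a polynomial of bidegree
$(k+j,j)$. Then $V\subset W_0\subset W_1\subset\cdots$. By the
Stone--Weierstrass theorem the union is dense in the Banach space of
continuous sections, in which $\cG(n)$ is open. Hence $\cG(n)$ is weakly
equivalent to the colimit of the spaces $W_j^\times=W_j\cap\cG(n)$, see
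\cite{Pal}.

Fix $W=W_j$ with $j\ge\rho$. Multiplying by functions $|\ell(z)|^2/|z|^2$,
with $\ell$ linear, shows that $W\to E_S$ is onto for \emph{every} set $S$
of at most $\rho$ points. We will prove that
\begin{equation}\label{goal}
H^i(W^\times;\F)\longrightarrow H^i(V^\times;\F)
\text{ is bijective for }i<\rho
\end{equation}
for every field $\F$. This suffices. Indeed, the pair
$(W^\times,V^\times)$ is semialgebraic and has finitely generated homology,
so \eqref{goal} implies that $H_i(W^\times,V^\times;\Z)=0$ for $i<\rho$.
Both statements then pass to the colimit over $j$.

\smallskip
\emph{Step 2: the resolution.}
Let $\Sigma=W-W^\times$. The probability measures on $P$ supported on fewer
than $\rho$ points form a compact semialgebraic set, as one sees by
recording sufficiently many moments. Let $\mathscr X$ be the space of pairs
$(w,\nu)$, where $w\in W$ and $\nu$ is such a measure supported in $Z(w)$.
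The projection $p:\mathscr X\to W$ is proper and semialgebraic, with image
$\Sigma$. Put $\mathscr L=Rp_*\F$, and define $\mathscr C$ by the triangle
\begin{equation}\label{triangle}
\F_\Sigma\longrightarrow\mathscr L\longrightarrow\mathscr C
\end{equation}
of constructible complexes on $W$. The stalk of $\mathscr C$ at
$w\in\Sigma$ is the reduced cohomology of $p^{-1}(w)$. It vanishes when
$Z(w)$ has fewer than $\rho$ points, for then the fiber is a simplex.

For $Y\subset W$ and $s\le\rho$ let
\[
I_s(Y)=\{(w,S)\in Y\times\Conf_s:S\subset Z(w)\}.
\]
The space $I_s(W)$ is a vector bundle over $\Conf_s$, of total dimension
$\dim W-2s$. Let $q_s:I_s(W)\to W$ be the projection. Filter $\mathscr X$
by the size of the support of $\nu$. The $s$-th stratum is a bundle of open
$(s-1)$-simplices over $I_s(W)$. So $\mathscr L$ has a finite filtration
with quotients
\[
\mathscr L_s=Rq_{s!}(\sgn)[1-s],\qquad 1\le s<\rho,
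\]
where $\sgn$ is the sign local system on $\Conf_s$.

Let $Y$ be either $W$ or its submanifold $V^\circ=V-\bar B$. For a
constructible complex $\mathscr A$ on $W$ put
\[
h^i_Y(\mathscr A)=\Ext^i_Y(\mathscr A|_Y,\F)
\cong H_c^{\dim Y-i}(Y;\mathscr A)^\vee,
\]
the isomorphism being Verdier duality \cite{KS}. There are restriction maps
$h_W^i(\mathscr A)\to h^i_{V^\circ}(\mathscr A)$, natural in $\mathscr A$
and compatible with triangles. Since $\bar B\subset\Sigma$, for
$\mathscr A=\F_\Sigma$ this is the restriction
\begin{equation}\label{restriction}
H^i(W,W^\times)\longrightarrow H^i(V^\circ,V^\times).
\end{equation}

\smallskip
\emph{Step 3: the error term.}
A section in $V^\circ$ has fewer than $\rho$ zeros, so
$\mathscr C|_{V^\circ}=0$. Now consider the $w\in W$ with at least $\rho$
zeros and with $\dim Z(w)=\delta$. Over such a point the fiber of $q_\rho$
has dimension $\rho\delta$. Hence these $w$ form a semialgebraic set of
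dimension at most $\dim W-2\rho-\rho\delta$. Over it the fibers of $p$ have
dimension at most $(\rho-1)\delta+\rho-2$. The sum of the two bounds is at
most $\dim W-\rho-2$, so $H^*_c(W;\mathscr C)$ vanishes above this degree.
In other words $h_W^i(\mathscr C)=0$ for $i\le\rho+1$. By
\eqref{triangle},
\begin{equation}\label{replace}
h^i_Y(\mathscr L)\cong h^i_Y(\F_\Sigma)\qquad\text{for }i\le\rho
\text{ and }Y=W,\,V^\circ.
\end{equation}

\smallskip
\emph{Step 4: the graded pieces.}
Let $1\le s<\rho$. The zero set of a section in $V^\circ$ is independent.
So $I_s(V^\circ)$ is the complement in $Y_s$ of the closed set in
Proposition \ref{dimension}(3). In particular $I_s(Y)$ is an oriented
manifold of dimension $\dim Y-2s$ for both choices of $Y$. Base change and
Poincar\'e duality give
\[
h^i_Y(\mathscr L_s)\cong H^{i-s-1}(I_s(Y);\sgn).
\]
At a point $(f,S)$ of $I_s(V^\circ)$, the image of the derivative of $q_s$
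contains the kernel of $W\to E_S$. By (S1) this kernel and $V$ together
span $W$. Thus $q_s$ is transverse to $V^\circ$. It follows that the
restriction map $h_W^i(\mathscr L_s)\to h^i_{V^\circ}(\mathscr L_s)$ is the
one induced by the inclusion $I_s(V^\circ)\subset I_s(W)$.

Up to homotopy equivalence this inclusion is the composite
\[
I_s(V^\circ)\subset Y_s\simeq\Conf_s^\circ\subset\Conf_s\simeq I_s(W).
\]
By Proposition \ref{dimension}, each of the two inclusions is the
complement of a closed subvariety of complex codimension at least $\rho-s$
in a smooth variety. The composite is therefore
$(2(\rho-s)-1)$-connected. So the restriction map is bijective for
$i\le2\rho-s-1$ and injective for $i=2\rho-s$. As $s<\rho$, it is in
particular bijective for $i\le\rho$ and injective for $i=\rho+1$. By the
five lemma the same holds with $\mathscr L$ in place of $\mathscr L_s$.

\smallskip
\emph{Step 5: conclusion.}
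By Step 4 and \eqref{replace}, the map \eqref{restriction} is bijective for
$i\le\rho$. The space $W$ is contractible, and $V^\circ$ is
$(2\rho-2)$-connected by Proposition \ref{dimension}(2). Since
$\rho\le2\rho-2$, for $i\le\rho$ we may identify \eqref{restriction} with
$\widetilde H^{i-1}(W^\times)\to\widetilde H^{i-1}(V^\times)$. This proves
\eqref{goal}.
\end{proof}

\section{Identifying the infinite loop space}\label{identifying}

We first identify $\cG_\infty$, and then transfer the result to
$\cU_\infty^+$. It is convenient to allow mixed weights. For
$w\in\{1,k\}^n$ let $\cG(w)$ be the space of nowhere zero sections of
$\bigoplus_j\cO(w_j)$ over $P$, based at the section $(z_j^{w_j})_j$. The
two constant weights give $\cF(n)$ and $\cG(n)$. Raising one component of
weight $1$ to the $k$-th power defines a based map $\cG(w)\to\cG(w')$,
which we call an \emph{elementary step}.

Up to homotopy, $\cG(w)$ is the section space of a bundle of based spheres
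$S^{2n-1}$ over a manifold of dimension $2n-2$. The map
$S^{2n-1}\to QS^{2n-1}$ is $(4n-3)$-connected. So $\cG(w)$ has a
$(2n-1)$-connected map to the zeroth space of the spectrum $\mathbf G(w)$
of sections of the fiberwise suspension spectrum, and this map is natural
for elementary steps. Since $TP\oplus\C\cong\cO(1)^{\oplus n}$, Atiyah
duality \cite{At} identifies $\mathbf G(w)$ with a Thom spectrum:
\begin{equation}\label{thom}
\mathbf G(w)\simeq\Sigma P^{\xi(w)},\qquad
\xi(w)=\sum_j\big(\cO(w_j)-\cO(1)\big).
\end{equation}
It has one cell in each of the dimensions $1,3,\dots,2n-1$. In particular
$\pi_1\cG(w)\cong\Z$. An elementary step has degree $k$ on the fibers, so
under the Thom isomorphisms it induces multiplication by $k$ on
$H_*(\mathbf G(w);\Z)$.

For the weight $(1,\dots,1)$ the spectrum in \eqref{thom} is
$\Sigma^\infty\Sigma P_+$. This case is due to Becker and Schultz
\cite{BS}. They construct maps $\cF(n)\to Q(\Sigma\CP^{n-1}_+)$ that are
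compatible with stabilization and are isomorphisms on $\pi_i$ for $i<2n-3$.
Thus
\begin{equation}\label{bs}
\cF_\infty\simeq Q(\Sigma\CP^\infty_+).
\end{equation}

\begin{proposition}\label{localization}
The spaces $\cF_\infty$ and $\cG_\infty$ are abelian, and
$\theta:\cF_\infty\to\cG_\infty$ is the localization away from $k$.
\end{proposition}

\begin{proof}
The first claim follows from Propositions \ref{nilpotent} and
\ref{examples satisfy}. The map $\theta:\cF(n)\to\cG(n)$ is a composite of
$n$ elementary steps. So it is an isomorphism on $\pi_i\otimes\Z[\frac1k]$
for $i\le2n-2$, and in the limit for all $i$. It remains to show that
$\pi_i(\cG_\infty)$ is uniquely $p$-divisible for each prime $p$ dividing
$k$.

Let $\mathbb S/p$ be the mod $p$ Moore spectrum, whose homotopy groups are
killed by $p^2$. Consider the Atiyah--Hirzebruch spectral sequence
\[
H_*(\mathbf G(w);\Z)\otimes\pi_*(\mathbb S/p)\Longrightarrow
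\pi_*(\mathbf G(w)\wedge\mathbb S/p).
\]
A composite of two elementary steps is zero on the $E^2$-term, and so it
lowers filtration. In each total degree up to $i+1$ there are at most $i+1$
nonzero filtration quotients. Hence a composite of $a=2(i+1)$ elementary
steps is zero on the mod $p$ homotopy groups in degrees $i$ and $i+1$. By
the universal coefficient sequence, on $\pi_i$ such a composite has image
in the multiples of $p$ and kills every element of order $p$.

The stabilization map $\cG(n)\to\cG(n+a)$ is the map
$g\mapsto g\times\mathrm{id}_{\C^a}$ followed by $a$ elementary steps. So
for $n>i$ it makes every element of $\pi_i\cG(n)$ divisible by $p$, and it
kills the elements of order $p$. The claim follows on passing to the
colimit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The range in Theorem \ref{range} tends to infinity with $n$. Therefore
$\nabla:\cU_\infty\to\cG_\infty$ is an isomorphism on integral homology. By
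Propositions \ref{nilpotent} and \ref{examples satisfy}, the commutator
subgroup of $\pi_1(\cU_\infty)$ is perfect and $\cU_\infty^+$ is nilpotent.
As $\cG_\infty$ is abelian, $\nabla$ factors through a map
\[
\nabla^+:\cU_\infty^+\longrightarrow\cG_\infty.
\]
This is a homology isomorphism between nilpotent spaces, and hence a weak
equivalence \cite{Dror}. In particular $\cU_\infty^+$ is abelian.

All the hypotheses of Theorem \ref{aglt} now hold for $\cU$, $\cF$ and
$\cG$. So $\cU_\infty^+$ is an infinite loop space. Together with
Proposition \ref{localization} we obtain equivalences of infinite loop
spaces
\[
\cU_\infty^+\xrightarrow{\ \nabla^+\ }\cG_\infty
\xleftarrow{\ \theta\ }\cF_\infty[\tfrac1k],
\]
and \eqref{bs} completes the proof.
\end{proof}

\begin{remark}
The proof shows that, as an infinite loop space, $\cU_\infty^+$ depends
only on the set of primes dividing $d-1$. The structure in question
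corresponds to the join of equivariant maps in $\cF_\infty$. We do not
assert that it agrees with the loop sum on $Q(\Sigma\CP^\infty_+)$.
\end{remark}

\section{Stability, periodicity and moduli}\label{applications}

We now return to a finite number of variables. Let
$\rho=\lfloor\frac{d-1}2\rfloor(n-1)$, so that $\rho\ge n-1$, and let
$\xi=\cO(k)-\cO(1)$. Theorem \ref{range} and \eqref{thom} combine to give

\begin{theorem}\label{finite}
For $i<\min(\rho-1,2n-1)$ there is an isomorphism
\[
H_i(\cU(n);\Z)\cong H_i\big(\Omega^\infty\Sigma(\CP^{n-1})^{n\xi};\Z\big).
\]
\end{theorem}

\begin{proof}[Proof of Corollary \ref{stability}]
For (1), let $i<n-2$ and use coefficients in $\Z[\frac1k]$. The maps
\[
\cU(n)\xrightarrow{\ \nabla\ }\cG(n)\xleftarrow{\ \theta\ }\cF(n)
\]
commute with stabilization. The first is an isomorphism on $H_i$ by Theorem
\ref{range}. So is the second, since in this range it is modelled by a map
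of infinite loop spaces that is an equivalence away from $k$. The same
holds for $n+1$. Finally $\cF(n)\to\cF(n+1)$ is an isomorphism on $H_i$ by
the theorem of Becker and Schultz.

For (2), fix $i$ and let $n$ be large. The inclusion of $\CP^i$ in
$\CP^{n-1}$ induces a $(2i+2)$-connected map of suspended Thom spectra. By
Theorem \ref{finite}, the group $H_i(\cU(n);\Z)$ therefore depends only on
the homotopy type of $(\CP^i)^{n\xi}$. This in turn depends only on the
class of $n\xi$ in the finite group $\widetilde J(\CP^i)$, see \cite{At}.

For (3), recall that $\cG(n)$ is nilpotent \cite{Mol}. The sphere
$S^{2n-1}$ is rationally an Eilenberg--Mac~Lane space, so
$\pi_i(\cG(n))\otimes\Q\cong H^{2n-1-i}(P;\Q)$ for $i\ge1$. Hence the
minimal model of $\cG(n)$ has one generator in each of the degrees
$1,3,\dots,2n-1$, and the Betti numbers of $\cG(n)$ are at most those of
$GL_n(\C)$. By Theorem \ref{range} the same bound holds for $\cU(n)$ below
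degree $\rho$. On the other hand, Peters and Steenbrink \cite{PS} proved
that for $d\ge3$
\[
H^*(\cU(n);\Q)\cong H^*(GL_n(\C);\Q)\otimes H^*(\cM(n);\Q)
\]
as graded vector spaces. Thus $H^i(\cM(n);\Q)=0$ for $0<i<\rho$.
\end{proof}

For cubics of dimension $N$ we have $n=N+2$ and $\rho=N+1$, which is the
vanishing stated in the abstract. For Calabi--Yau hypersurfaces, where
$d=n$, the range grows like $n^2/2$.

\begin{example}
The spectrum $\Sigma(\CP^{n-1})^{n\xi}$ has cells in dimensions
$1,3,5,\dots$. The $3$-cell is attached by the Hopf map exactly when
$w_2(n\xi)\ne0$, that is, when $n(d-2)$ is odd. The zeroth space is an
H-space with fundamental group $\Z$. It is therefore the product of a
circle with its universal cover, and $H_2\cong\pi_2$. So for $n\ge5$
\[
H_2(\cU(n);\Z)\cong
\begin{cases}\Z/2&\text{if $nd$ is even,}\\ 0&\text{if $nd$ is odd.}\end{cases}
\]
Hence Corollary \ref{stability}(1) cannot hold with integer coefficients,
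even as an abstract isomorphism of groups, when $d$ is odd.
\end{example}

The same arguments apply to the space $\cR(n)$ of $n$-tuples of forms of
degree $k$ with no common zero. Its quotient by the scalars is the space of
holomorphic self-maps of $\CP^{n-1}$ of algebraic degree $k$. Mostovoy
\cite{Mos} compared such spaces with spaces of continuous maps, in a range
which for self-maps grows with $k$ but not with $n$.

\begin{theorem}\label{endo}
Let $k\ge2$. The inclusion $\cR(n)\subset\cG(n)$ is an isomorphism on
homology with field coefficients below degree $(k-1)(n-1)$. The plus
construction $\cR_\infty^+$ is an infinite loop space, and the gradient of
forms of degree $k+1$ induces an equivalence of infinite loop spaces
$\cU_\infty^+\simeq\cR_\infty^+$.
\end{theorem}

\begin{proof}
The first statement is Theorem \ref{compare} for $V=H^0(P,E)$, which is
$(k-1)$-separating by Lemma \ref{separating}. The proof of Theorem
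\ref{main} then shows that Theorem \ref{aglt} applies to $\cR$ and that
$\cR_\infty^+\to\cG_\infty$ is an equivalence. Since $\nabla:\cU\to\cG$
factors through $\cR$, the last statement follows.
\end{proof}

\end{document}
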